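\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{abcthm}{Theorem}
\renewcommand{\theabcthm}{\Alph{abcthm}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\htr}{h_{\rm tr}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Self-similar measures with arbitrary dense rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

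\begin{document}

\begin{abstract}
We consider self-similar measures on $\R^d$, $d\ge3$, whose rotation parts generate a dense subgroup of $\SO(d)$. We prove that such a measure is absolutely continuous once the entropy carried by the translation parts exceeds $d$ times the Lyapunov exponent. No spectral gap, algebraicity or separation is assumed, and the contraction ratios need not be close to $1$. In particular, randomly rotated Bernoulli convolutions are absolutely continuous for all but countably many ratios in $(2^{-1/d},1)$. We also prove power decay of the Fourier transform whenever two distinct compositions of the maps have the same linear part.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Absolute continuity}

By a contracting similarity of $\R^d$ we mean a map $\kappa(x)=A(\kappa)x+v(\kappa)$ with linear part $A(\kappa)=\lambda(\kappa)\theta(\kappa)$, where $0<\lambda(\kappa)<1$ and $\theta(\kappa)\in\SO(d)$. Let $\eta$ be a finitely supported probability measure on such maps, and let $\kappa_1,\kappa_2,\ldots$ be independent with law $\eta$. The self-similar measure $\nu$ of $\eta$ is the law of $\lim\kappa_1\cdots\kappa_n(0)$. We say that $\eta$ has \emph{dense rotations} if $\theta(\supp\eta)$ generates a dense subgroup of $\SO(d)$.

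Write $H$ for Shannon entropy. Put $\chi=-\E[\log\lambda(\kappa_1)]$ and
\[
h=\lim_{n\to\infty}\frac{H(\kappa_1\cdots\kappa_n)}n,\qquad
\htr=\lim_{n\to\infty}\frac{H(\kappa_1\cdots\kappa_n\,|\,A(\kappa_1\cdots\kappa_n))}n.
\]
Thus $\htr$ is the entropy of the random walk minus the entropy of its linear part. It is well known that $\nu$ is singular if $h<d\chi$. The main result of this paper goes in the other direction.

\begin{thm}\label{thm:ac}
Let $d\ge3$. Suppose that $\eta$ has dense rotations and that $\htr>d\chi$. Then $\nu$ is absolutely continuous, and its density belongs to the Sobolev space $W^{s,p}(\R^d)$ for some $s>0$ and $p>1$.
\end{thm}

The rotations, the ratios and the translations may have arbitrary real entries, and there is no exceptional set of parameters. The simplest examples are Bernoulli convolutions with random rotations.

\begin{cor}\label{cor:bernoulli}
Let $d\ge3$ and $0\ne v\in\R^d$. Let $U_1,U_2,\ldots$ be independent rotations with a common finitely supported law, whose support generates a dense subgroup of $\SO(d)$. Then the law of
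\[
\sum_{n=0}^\infty\pm\lambda^nU_1\cdots U_nv,
\]
with independent unbiased signs, is absolutely continuous for every $\lambda\in(2^{-1/d},1)$ that is transcendental over the field generated by the entries of $v$ and of the rotations.
\end{cor}

Here $h\le\log2+H(U_1)$, and $H(U_1)$ can be arbitrarily small. Hence $2^{-1/d}$ is the smallest threshold valid for all laws of the rotations, and the constant $d$ in Theorem~\ref{thm:ac} cannot be lowered.

On the line, Erd\H os \cite{Erd40} proved that Bernoulli convolutions are absolutely continuous for almost all $\lambda$ near $1$. Solomyak \cite{Sol95} extended this to almost all $\lambda>1/2$, and Shmerkin \cite{Shm14}, using Hochman's work \cite{Hoc14}, showed that the exceptions have dimension zero. The analogue of Theorem~\ref{thm:ac} is false on the line. There $\htr=h$, and Simon and V\'ag\'o \cite{SV19} give singular self-similar measures with $h>\chi$.

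Lindenstrauss and Varj\'u \cite{LV16} discovered that rotations can remove all exceptional parameters when $d\ge3$. They assume that the averaging operator of $\theta(\kappa_1)$ on $L^2(\SO(d))$ has a spectral gap, and they obtain a density with any prescribed number of derivatives if the ratios are close enough to $1$. The gap is known for dense rotations with algebraic entries, by Bourgain and Gamburd \cite{BG08} and Benoist and de Saxc\'e \cite{BdS16}. It is open in general, even for almost every choice of rotations. Kittle and Kogler \cite{KK24} replaced the gap by exponential separation. Their criterion asks that $h/\chi$ be large in terms of the rotations and the rate of separation. Theorem~\ref{thm:ac} uses neither hypothesis, and its threshold is explicit.

Let us also say what is not proved here. We do not establish the spectral gap. For dense rotations and $d\ge3$ one expects absolute continuity as soon as $h>d\chi$, cf.\ \cite{KK24}, and Theorem~\ref{thm:ac} misses this by the entropy of the linear parts. In particular, if the linear part of a composition always determines the composition, then our theorems say nothing.

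\subsection{Fourier decay}

Sahlsten \cite[Problem 4.4]{Sah23} asks whether dense rotations imply power decay of $\wh\nu$ for every non-trivial $\nu$. Under the spectral gap assumption this follows from the method of \cite{LV16}, see \cite[Theorem 4.3]{Sah23}. Without it, only slower decay was available. We show that a single coincidence among the linear parts can take the place of the gap.

\begin{thm}\label{thm:decay}
Let $d\ge3$, and suppose that $\eta$ has dense rotations. Suppose that the semigroup generated by $\supp\eta$ contains two distinct maps with the same linear part. Then there are $c,C>0$ such that $|\wh\nu(\xi)|\le C|\xi|^{-c}$ for all $\xi\neq0$.
\end{thm}

The last hypothesis holds whenever two non-commuting maps in the semigroup have commuting rotation parts. For example, it holds if the maps have no common fixed point and one of the rotations has finite order.

\subsection{Ideas of the proofs}

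After conditioning on the linear parts, $\nu$ becomes an infinite convolution. This device comes from \cite{GSSY16,SSS18}. Following Shmerkin \cite{Shm14}, we split the convolution into a sparse factor, which supplies Fourier decay, and a main factor, which has full dimension. Both properties have to be established for every parameter.

Suppose that the sparse factor has no power decay. Then the random images of a large frequency stay close to a fixed lattice most of the time, with non-negligible probability. An entropy version of the Erd\H os--Kahane argument \cite{Erd40,Kah71} turns this into a measure which lives near the lattice and is almost invariant under the rotations. The central result of the paper, Theorem~\ref{thm:technical}, says that no such measure exists.

Statements of this type are behind the proofs of relative property (T) by Burger \cite{Bur91} and Shalom \cite{Sha99}; see also \cite{CT11}. Those proofs use an unbounded linear action, whereas our group is bounded. We construct, from the almost invariant measures themselves, a new absolute value on a ring generated by traces. The construction is modelled on the proof that the Berkovich spectrum is non-empty \cite{Ber90}. If the group is unbounded for this absolute value, then an argument of Furstenberg \cite{Fur76} gives a contradiction. The bounded case is excluded by an almost law on the unitary group. Almost laws were used for a related purpose by Chen, Hurtado and Lee \cite{CHL21}.

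For the main factor we need full dimension without separation. On the line, the dimension formula without separation was proved recently by OpenAI \cite{OAI26} and by Kittle and Kogler \cite{KK26}, who note that their method extends to virtually solvable groups of rotations. As in \cite{Hoc14} and in those papers, we start from the observation that a long block of digits has much entropy below its natural scale. We then use the rotations to show that, if the dimension were less than $d$, a fixed proportion of this entropy could be read off from the limit point. Only Varj\'u's polylogarithmic bound on the gap \cite{Var13} is needed for this. Jin and Sahlsten \cite{JS26} have used the same bound to study projections of self-similar measures.

\subsection{Organization of the paper}

Section~\ref{sec:notation} sets up the two factors and states three technical results. The first of them, Theorem~\ref{thm:technical}, is proved in Sections~\ref{sec:seminorms} and~\ref{sec:technical}. Section~\ref{sec:decay} treats the sparse factor and proves Theorem~\ref{thm:decay}. Section~\ref{sec:dimension} treats the main factor. Theorem~\ref{thm:ac} and Corollary~\ref{cor:bernoulli} are deduced in Section~\ref{sec:ac}.

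\section{Notation}\label{sec:notation}

Throughout, $d\ge3$. We write $\|y\|_\Z$ for the distance from $y\in\R$ to $\Z$, $\|m\|$ for the total variation norm of a measure, and $\wh m(\xi)=\int e^{-2\pi i\langle\xi,x\rangle}\,dm(x)$. The letters $c,C$ denote positive constants that may change from line to line.

\begin{thm}\label{thm:technical}
Let $S\subset\SO(d)$ be a finite set generating a dense subgroup, and let $0\ne u\in\R^d$. There is $\e>0$ such that no probability measure $m$ on $\R^d$ satisfies both $\|sm-m\|\le\e$ for all $s\in S$ and
\[
m\bigl(\{\xi:|\xi|\ge1/\e,\ \|\langle\xi,u\rangle\|_\Z\le\e\}\bigr)\ge1-\e.
\]
\end{thm}

The next lemma provides the maps from which the sparse factor is built. Note that the hypotheses of Theorem~\ref{thm:ac} imply those of Theorem~\ref{thm:decay}, since $\htr>0$.

\begin{lem}\label{lem:block}
Under the hypotheses of Theorem~\ref{thm:decay}, for all large $l$ the support of $\eta^{*l}$ contains a family of maps
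\begin{equation}\label{eq:block}
x\mapsto\lambda_0\sigma x+b_\sigma+\sum_{i=1}^da_iu_i,\qquad\sigma\in\Sigma,\quad a\in\{0,1\}^d,
\end{equation}
where $u_1,\ldots,u_d$ is a basis of $\R^d$, and $\Sigma\subset\SO(d)$ is a finite set such that $\Sigma\Sigma^{-1}$ generates a dense subgroup.
\end{lem}

\begin{proof}
Two distinct contractions with the same linear part have different fixed points, so they do not commute. Composing them in both orders gives two words of equal length of the form $\kappa$ and $\kappa+u$, with $u\ne0$. The rotation parts of words are dense in $\SO(d)$. Hence there are words $\pi_1,\ldots,\pi_{d-1}$ such that the coefficients of $a_1,\ldots,a_d$ in
\begin{equation}\label{eq:prefix}
(\kappa+a_1u)\pi_1(\kappa+a_2u)\cdots\pi_{d-1}(\kappa+a_du)
\end{equation}
are linearly independent vectors.

The words that use every element of $\supp\eta$ exactly $r$ times have the same length and ratio. Let $\Sigma_r$ be the set of their rotation parts, and let $G_r$ be the closed group generated by $\Sigma_r\Sigma_r^{-1}$. These groups increase with $r$. Their union contains $\theta(\pi\pi')\theta(\pi'\pi)^{-1}$ for all words $\pi,\pi'$, so it is dense, because $\SO(d)$ is perfect. The identity component $G^\circ$ of $G_r$ is eventually constant, hence normal in $\SO(d)$. By Jordan's theorem, the finite groups $G_r/G^\circ$ satisfy a common law $[x^k,y^k]=1$. So does the connected compact group $\SO(d)/G^\circ$, which is therefore abelian, and thus trivial. Hence $G_r=\SO(d)$ for some $r$. To finish, append to \eqref{eq:prefix} one such word for each element of $\Sigma_r$, and then a fixed word that brings the length to $l$.
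\end{proof}

Replacing $\eta$ by $\eta^{*l}$ does not change $\nu$, and it multiplies $h,\htr,\chi$ by $l$. So from now on we assume that $\eta=q\eta_0+(1-q)\eta_1$, where $\eta_0$ is uniform on the maps \eqref{eq:block}, $\eta_1$ is a probability measure, and $q>0$ is as small as we wish. Accordingly, each index $j$ is \emph{marked} with probability $q$, and $\kappa_j$ has law $\eta_0$ if $j$ is marked and law $\eta_1$ otherwise.

Let $\kappa_j'$ be obtained from $\kappa_j$ by setting its digits $a_{j,1},\ldots,a_{j,d}$ to zero if $j$ is marked, and let $\kappa_j'=\kappa_j$ otherwise. Let $\omega_j$ record $A(\kappa_j)$ and whether $j$ is marked, and put $\omega=(\omega_j)_{j\ge1}$. We write
\begin{gather*}
A_n=A(\kappa_1\cdots\kappa_n),\qquad \tau_n=-\log\|A_n\|,\\
Y_n=\kappa_1'\cdots\kappa_n'(0),\qquad X=\lim Y_n.
\end{gather*}
Let $\nu_\omega$ and $\beta_\omega$ be the conditional laws, given $\omega$, of $X$ and of
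\[
\sum_{j\text{ marked}}A_{j-1}\sum_{i=1}^da_{j,i}u_i.
\]
These two vectors are independent given $\omega$, so
\begin{equation}\label{eq:split}
\nu=\E[\beta_\omega*\nu_\omega].
\end{equation}

\begin{prp}\label{prp:decay}
There is $c_1>0$ such that $\E|\wh\beta_\omega(\xi)|\le C|\xi|^{-c_1}$ for all $\xi\ne0$.
\end{prp}

The map $\kappa_1\cdots\kappa_n$ has entropy at least $nh$, and it is determined by $Y_n$, by $\omega_1,\ldots,\omega_n$ and by the digits. Therefore
\[
H(Y_n\,|\,\omega)\ge n\bigl(h-H(A(\kappa_1))-H(q,1-q)-qd\log2\bigr).
\]
Suppose that $\htr>d\chi$. If we first take $l$ large and then $q$ small, we obtain a number $c_2>0$ with
\begin{equation}\label{eq:excess}
H(Y_n\,|\,\omega)\ge(d\chi+c_2)n\qquad\text{for all }n.
\end{equation}

We denote mutual information by $I(\,\cdot\,;\,\cdot\,)$, and $G$ is a standard Gaussian vector independent of everything else. For a bounded random vector $Z$ put $I_r(Z)=I(Z;Z+rG)$. These quantities are always computed for fixed $\omega$, so they are functions of $\omega$. Let
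\[
F(t)=\E[I_{e^{-t}}(X)],\qquad t\in\R.
\]

\begin{prp}\label{prp:dimension}
If \eqref{eq:excess} holds, then $F(t)/t\to d$ as $t\to\infty$.
\end{prp}

\section{Invariant measures on seminorms}\label{sec:seminorms}

In this section, $R$ is a commutative ring generated by $x_1,\ldots,x_m$, $M$ is a free $R$-module with basis $e_1,\ldots,e_D$, and $\Gamma$ is a countable group acting $R$-linearly on $M$. A \emph{seminorm} is an even, subadditive function $N:M\to[0,\infty)$ with $N(0)=0$. No homogeneity is required. We put $\|N\|=\max_iN(e_i)$ and $gN=N\circ g^{-1}$.

Let $\Omega'$ be the set of non-zero seminorms satisfying
\begin{equation}\label{eq:admissible}
\max_iN(x_iv)\le2N(v)\qquad\text{for all }v\in M,
\end{equation}
taken up to positive scalars. For such seminorms we have $N(rv)\le C_rN(v)$ and $N(v)\le C_v\|N\|$, with constants depending only on $r\in R$ and on $v\in M$. With the normalization $\|N\|=1$ and the topology of pointwise convergence, $\Omega'$ is therefore a compact metrizable space on which $\Gamma$ acts continuously. Let $\Omega\subset\Omega'$ be the closed invariant subset on which \eqref{eq:admissible} holds with equality for all $v$.

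\begin{prp}\label{prp:place}
Let $P\in R$. Suppose that $\Omega$ carries a $\Gamma$-invariant probability measure for which
\begin{equation}\label{eq:unbounded}
\sup_{j\ge0}\,(3/2)^j\|N\circ P^j\|=\infty
\end{equation}
with positive probability. Then there is a multiplicative and subadditive function $|\cdot|_*:R\to[0,\infty)$ with
\[
|P|_*\ge2/3,\qquad\max_i|x_i|_*=2,
\]
and there is a $\Gamma$-invariant probability measure on
\[
\Omega_*=\{N\in\Omega:N(rv)=|r|_*N(v)\text{ for all }r\in R,\ v\in M\}.
\]
\end{prp}

\begin{proof}
List all pairs $(f,t)$ with $f\in R$ and $t$ a positive rational, starting with $(P,2/3)$. For each pair in turn we shall impose one of the two conditions
\begin{align}
N(fv)&\le tN(v)\quad\text{for all }v,\label{eq:le}\\
N(fv)&\ge tN(v)\quad\text{for all }v,\label{eq:ge}
\end{align}
so that the closed subset $\Omega_k$ of $\Omega$ defined by the first $k$ conditions still carries an invariant probability measure $\mu_k$.

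Suppose that $\mu_k$ is given, and let $(f,t)$ be the next pair. Define
\[
T_JN(v)=\max_{0\le j\le J}t^{-j}N(f^jv).
\]
Since $R$ is commutative, $T_J$ preserves each of the conditions that define $\Omega_k$, including equality in \eqref{eq:admissible}. It commutes with $\Gamma$, and
\begin{equation}\label{eq:sandwich}
T_JN(v)-N(v)\le t^{-1}T_JN(fv)\le T_{J+1}N(v).
\end{equation}
The Borel set $B=\{N:\sup_J\|T_JN\|<\infty\}$ is $\Gamma$-invariant. If $N\in B$, then $T_JN$ converges, and by \eqref{eq:sandwich} the limit satisfies \eqref{eq:le}. If $N\notin B$, then every limit point of $T_JN/\|T_JN\|$ satisfies \eqref{eq:ge}. Condition $\mu_k$ on the complement of $B$ if this has positive measure, and leave it unchanged otherwise. Push the result forward by $T_J$, and let $\mu_{k+1}$ be a weak limit point as $J\to\infty$. This measure is invariant, and it is supported on \eqref{eq:ge} or on \eqref{eq:le}, respectively. By \eqref{eq:unbounded}, the first pair receives the condition \eqref{eq:ge}.

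A weak limit point of the $\mu_k$ is an invariant measure on $\bigcap\Omega_k$. Let $|f|_*$ be the infimum of those $t$ for which \eqref{eq:le} was imposed. It is at most $C_f$, and \eqref{eq:ge} was imposed for all positive rational $t<|f|_*$. Thus $N(fv)=|f|_*N(v)$ on $\bigcap\Omega_k$. The stated properties of $|\cdot|_*$ follow by choosing $N$ and $v$ with $N(v)\ne0$.
\end{proof}

The zeros of $|\cdot|_*$ form a prime ideal $\mathfrak p$. Let $\K$ be the completion of the fraction field of $R/\mathfrak p$. Every $N\in\Omega_*$ induces a $\K$-homogeneous seminorm on $M\otimes\K=\K^D$. These seminorms are uniformly Lipschitz, so $N(v)$ is a continuous function of $N$ for every $v\in\K^D$. The following is a form of Furstenberg's lemma \cite{Fur76}.

\begin{lem}\label{lem:furstenberg}
Assume the conclusion of Proposition~\ref{prp:place}. Suppose that the eigenvalues of some $g\in\Gamma$ on $\K^D$ do not all have the same absolute value. Write $\K^D=V^+\oplus V^-$, where $V^+$ corresponds to the eigenvalues of largest absolute value and $V^-$ to the others. Then there is a non-zero linear form on $\K^D$ which, for every $g'\in\Gamma$, vanishes on $g'V^+$ or on $g'V^-$.
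\end{lem}

\begin{proof}
The decomposition is defined over $\K$, because conjugate elements over a complete field have the same absolute value. Let $a^\pm(N)$ be the maximum of $N$ on a fixed basis of $V^\pm$, and put $\varphi=a^-/(a^++a^-)$. We have
\[
a^+(N)\le C\|g^{-k}|_{V^+}\|\,a^+(N\circ g^k),\qquad a^-(N\circ g^k)\le C\|g^k|_{V^-}\|\,a^-(N).
\]
By the spectral radius formula, $\varphi(N\circ g^k)\to0$ unless $\varphi(N)=1$. By invariance of the measure, $\varphi\in\{0,1\}$ almost surely. So there is $N$ with $\varphi(N\circ g')\in\{0,1\}$ for all $g'\in\Gamma$. Any non-zero linear form that vanishes on the proper subspace $\{v:N(v)=0\}$ has the required property.
\end{proof}

\section{Almost invariant measures near a lattice}\label{sec:technical}

We prove Theorem~\ref{thm:technical} in this section. Let $\Gamma$ be the group generated by $S$. We first choose $R$, $M$ and $P$ for which the hypothesis of Proposition~\ref{prp:place} cannot hold. Then we show that it would hold if the theorem were false. We use the following result, which is also attributed to unpublished work of Lindenstrauss.

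\begin{abcthm}[Thom \cite{Tho13}]\label{thm:thom}
For all $D$ and $\e>0$ there is a non-trivial word $w$ in the free group on two generators such that $\|w(a,b)-1\|\le\e$ for all unitary $D\times D$ matrices $a,b$.
\end{abcthm}

\subsection{A ring of traces}

Let $\cA\subset M_d(\R)$ be the $\Z$-span of $\Gamma$. As $d\ge3$, its real span is $M_d(\R)$. Hence $\cA$ is a prime ring satisfying a polynomial identity, and its centre $\mathcal Z$ consists of real scalars. Let $k\subset\R$ be the fraction field of $\mathcal Z$. By Posner's theorem \cite[Theorem 1.7.9]{Row80}, $\cB=k\cA$ is a finite dimensional central simple $k$-algebra. So the surjection $\cB\otimes_k\R\to M_d(\R)$ is an isomorphism, and $\cB$ has a basis $e_1,\ldots,e_D\in\Gamma$ with $D=d^2$.

Left multiplication by $g\in\Gamma$ on $\cB$ has determinant $1$ and trace $T(g)=d\tr g\in k$. The discriminant $\Delta_0=\det(T(e_ie_j))$ is non-zero. Take $w$ from Theorem~\ref{thm:thom} with $\e=1/(2D)$. Since $\SO(d)$ contains a non-abelian free group and $\Gamma$ is dense, there are $a,b\in\Gamma$ with $\gamma=w(a,b)\ne1$. Then $Q=D-T(\gamma)\ne0$.

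Let $R_0\subset k$ be the ring generated by the finitely many traces
\begin{equation}\label{eq:traces}
T(\gamma),\quad T(e_ie_j),\quad T(e_ie_je_l),\quad T(s^{\pm1}e_ie_j)\qquad(s\in S).
\end{equation}
By Cramer's rule, the $R_0[1/\Delta_0]$-span of the $e_i$ is closed under products and under left multiplication by $\Gamma$.

\begin{lem}\label{lem:generic}
There is a non-zero multiple $\Delta\in R_0$ of $\Delta_0$ such that the following holds for $R=R_0[1/\Delta]$ and $M=\bigoplus Re_i$. Let $R\to\K$ be a homomorphism to a field, let $v,v'\in M\otimes\K$ be non-zero, and let $\ell$ be a non-zero linear form on $M\otimes\K$. Then $\ell(gve_i)\ell(gv'e_j)\ne0$ for some $g\in\Gamma$ and some $i,j$.
\end{lem}

\begin{proof}
The equations $\ell(gve_i)\ell(gv'e_j)=0$, for all $g,i,j$, define a closed subscheme of a product of three projective spaces over $R_0[1/\Delta_0]$. Its image in the spectrum of this ring is closed. It therefore suffices to show that the generic fibre is empty, and we can check this for the inclusion into $\C$.

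In that case $v,v'\in M_d(\C)$. The matrices $gve_i$ span $M_d(\C)$, so for some $i$ the function $g\mapsto\ell(gve_i)$ is not identically zero on $\SO(d)$. The same holds for $v'$ and some $j$. The product of these two analytic functions is not identically zero on the connected group $\SO(d)$, hence not on $\Gamma$.
\end{proof}

We fix these $R$ and $M$. As generators $x_i$ of $R$ we take $2$, $1/\Delta$ and the traces \eqref{eq:traces}. Write $\Delta$ as an integer polynomial in the traces \eqref{eq:traces}, and let $C_0$ bound this polynomial on the complex polydisc of radius $D$. Put
\[
P=\Delta Q^{l_0},\qquad\text{where }l_0\ge1\text{ and }C_02^{-l_0}\le1/D.
\]

\begin{lem}\label{lem:small}
Let $\iota:R\to\C$ be a homomorphism with $|\iota T(g)|\le D$ for all $g\in\Gamma$. Then $|\iota Q|\le1/2$ and $|\iota P|\le1/D$. In particular, the real number $P$ satisfies $0<|P|<1$.
\end{lem}

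\begin{proof}
The semisimplification of the representation of $\Gamma$ on $M\otimes_\iota\C$ has bounded character. The trace form on the algebra that it spans is non-degenerate, so this representation is bounded, and hence conjugate to a unitary one. The choice of $w$ gives $|\iota Q|\le1/2$, and the other claims follow.
\end{proof}

\begin{prp}\label{prp:nomeasure}
For these $R$, $M$ and $P$, there is no invariant probability measure on $\Omega$ for which \eqref{eq:unbounded} holds with positive probability.
\end{prp}

\begin{proof}
Suppose there is one, and let $|\cdot|_*$ and $\K$ be as in Section~\ref{sec:seminorms}. The spaces $V^\pm$ of Lemma~\ref{lem:furstenberg} are stable under right multiplication by the $e_i$, so the conclusion of that lemma contradicts Lemma~\ref{lem:generic}. Hence the eigenvalues of each $g\in\Gamma$ have a common absolute value, which is $1$ because the determinant is $1$.

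If $\K$ is non-archimedean, then $2$, $Q$ and all the traces have absolute value at most $1$. Since $\max|x_i|_*=2$, we get $|\Delta|_*=1/2$ and $|P|_*\le1/2$.

If $\K$ is archimedean, then by Ostrowski's theorem $|r|_*=|\iota r|^\alpha$ for some $\iota:R\to\C$ and $\alpha>0$, and Lemma~\ref{lem:small} applies. If $|1/\Delta|_*=2$, then again $|P|_*\le1/2$. Otherwise one of the other generators has $|x_i|_*=2$. This forces $D^\alpha\ge2$, so $|P|_*\le D^{-\alpha}\le1/2$.

In each case we contradict $|P|_*\ge2/3$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:technical}}

Suppose that the theorem fails. Then there are probability measures $m_n$ with $\|gm_n-m_n\|\to0$ for all $g\in\Gamma$, under which $|\xi|\to\infty$ and $\|\langle\xi,u\rangle\|_\Z\to0$ in probability. It follows that
\begin{equation}\label{eq:deep}
\|\langle\xi,vu\rangle\|_\Z\to0\quad\text{in probability}
\end{equation}
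for every $v\in\cA$. Any finite subset of $M\subset k\cA$ is moved into $\cA$ by a non-zero scalar $z\in\mathcal Z$, and the map $\xi\mapsto z\xi$ commutes with $\Gamma$. Applying such maps to a sufficiently sparse subsequence of the $m_n$, we may assume that \eqref{eq:deep} holds for every $v\in M$.

For $\xi\in\R^d$ define a seminorm on $M$ by
\[
N_\xi(v)=\sup_\alpha2^{-|\alpha|}\|\langle\xi,x^\alpha vu\rangle\|_\Z,
\]
where $x^\alpha$ runs over the monomials in the generators of $R$, and $|\alpha|$ is the degree. It satisfies \eqref{eq:admissible}, and we have $N_{g\xi}=gN_\xi$ and $N_{P\xi}=N_\xi\circ P$. Recall that $2$ is one of the generators, and that $\|2y\|_\Z=2\|y\|_\Z$ when $\|y\|_\Z\le1/4$. So if $N_\xi(v)\le1/4$, the monomial $1$ can be omitted from the supremum. This shows that
\begin{equation}\label{eq:escape}
\max_iN_\xi(x_iv)=2N_\xi(v)\qquad\text{whenever }N_\xi(v)\le1/4.
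\end{equation}
The vectors $e_iu$ span $\R^d$. Therefore
\begin{equation}\label{eq:floor}
\|N_\xi\|\ge c|\xi|\qquad\text{whenever }|\xi|\le r_0:=1/(2|u|).
\end{equation}
Since $0<|P|<1$ and $N_{P\xi}\le CN_\xi$, it follows that $N_\xi\ne0$ for every $\xi\ne0$.

By \eqref{eq:deep}, $\|N_\xi\|\to0$ in probability. After conditioning on events of probability tending to $1$, we may assume that $m_n$-almost surely $|\xi|>r_0$ and $\|N_\xi\|\le\delta_n$, where $\delta_n\to0$. Put $b_n=(\log\delta_n^{-1})^{-1/2}$, so that $b_n\to0$ and $b_n\delta_n^{-b_n}\to\infty$.

We now multiply $\xi$ by a random power of $P$. Let $J=J(\xi)$ be the least $j\ge0$ with $|P^j\xi|\le r_0$, and put
\[
w_j(\xi)=\bigl((4/3)^j\|N_{P^j\xi}\|\bigr)^{-b_n}.
\]
Sample $\xi$ from $m_n$, and then sample $j\in\{0,\ldots,J\}$ with probability proportional to $w_j(\xi)$. Let $\mu_n$ be the law of $N_{P^j\xi}$ in $\Omega'$, and let $\mu$ be a weak limit point of the $\mu_n$. We check three properties of $\mu$.

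First, $\mu$ is invariant. Indeed, $J(g\xi)=J(\xi)$, and $w_j(g\xi)/w_j(\xi)$ lies between $C_g^{-b_n}$ and $C_g^{b_n}$. Hence $\|g\mu_n-\mu_n\|\to0$.

Second, $\mu$ is supported on $\Omega$. For fixed $\delta>0$, the indices $j$ with $\|N_{P^j\xi}\|\ge\delta$ have total weight at most $C\delta^{-b_n}/b_n$, while $w_0\ge\delta_n^{-b_n}$. So $\|N_{P^j\xi}\|\to0$ in probability, and the claim follows from \eqref{eq:escape}.

Third, \eqref{eq:unbounded} holds with positive probability. Fix $l\ge1$. By \eqref{eq:floor}, we have $w_{J+1}+\cdots+w_{J+l}\le C_l\le w_0$ when $n$ is large. Thus $\sum_{j\le J}w_{j+l}\le\sum_{j\le J}w_j$, which says that $\E[w_{j+l}/w_j]\le1$. Jensen's inequality gives
\[
\int\frac1l\log\frac{\|N\circ P^l\|}{\|N\|}\,d\mu_n(N)\ge\log\frac34.
\]
The integrand is upper semicontinuous, and it is bounded above uniformly in $l$. So the inequality also holds for $\mu$. By Fatou's lemma, the upper limit of the integrand as $l\to\infty$ exceeds $\log(2/3)$ with positive probability.

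These three properties contradict Proposition~\ref{prp:nomeasure}. \qed

\section{Decay of the Fourier transform}\label{sec:decay}

We prove Proposition~\ref{prp:decay}. By \eqref{eq:split}, this also proves Theorem~\ref{thm:decay}.

Let $j_0<j_1<\cdots$ be the marked indices. Put $\sigma_k=\theta(\kappa_{j_k})$ and $\zeta_k=A_{j_k-1}^{\mathsf T}\xi$. Then
\[
|\wh\beta_\omega(\xi)|=\prod_{k\ge0}\prod_{i=1}^d|\cos(\pi\langle\zeta_k,u_i\rangle)|,\qquad\zeta_{k+1}=B_k\sigma_k^{-1}\zeta_k,
\]
where $B_k=\lambda_0A(\kappa_{j_k+1}\cdots\kappa_{j_{k+1}-1})^{\mathsf T}$. The $\sigma_k$ are independent and uniform on $\Sigma$, and they are independent of $\zeta_0$ and of all the $B_k$. The numbers $t_k=-\log\|B_k\|>0$ are i.i.d.\ with an exponential moment. Denote their mean by $\bar t$.

Let $\Lambda$ be the lattice dual to $\bigoplus\Z u_i$. We call $k$ \emph{resonant} if $\dist(\zeta_k,\Lambda)\le\delta$. Each index that is not resonant contributes a factor at most $1-c\delta^2$ to the product above.

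We choose a small $\alpha>0$, then $T$ with $\E[(1+t_k)1_{t_k>T}]\le\alpha/2$, and then $\delta\in(0,\alpha)$ small in terms of $\alpha$ and $T$. Let $n=\lfloor\bar t^{-1}\log|\xi|\rfloor$. By Cram\'er's theorem, outside an event of probability exponentially small in $n$ we have
\begin{equation}\label{eq:typical}
|\zeta_n|\le e^{\alpha n},\qquad|\zeta_{\lfloor n/2\rfloor}|\ge e^{\bar tn/4},\qquad\sum_{k<n}(1+t_k)1_{t_k>T}\le\alpha n.
\end{equation}
These conditions do not involve the $\sigma_k$. So the proposition follows from the next lemma.

\begin{lem}
If $\alpha$ and $\delta$ are small enough, then the following holds for all large $n$. Fix $\zeta_0$ and $(B_k)$ satisfying \eqref{eq:typical}. Then the probability that all but at most $\delta n$ of the indices $0\le k\le n$ are resonant is at most $e^{-\delta n}$.
\end{lem}

\begin{proof}
Suppose not, and condition on this event for the rest of the proof. The constants $C$ below do not depend on $\alpha,T,\delta,n$. We have
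\[
H(\sigma_0,\ldots,\sigma_{n-1})\ge n(\log|\Sigma|-\delta).
\]
Let $z_k$ be a point of $\Lambda$ nearest to $\zeta_k$. It is a function of $\sigma_0,\ldots,\sigma_{k-1}$, so the chain rule gives
\begin{equation}\label{eq:forward}
\sum_{k<n}H(\sigma_k\,|\,z_k)\ge n(\log|\Sigma|-\delta).
\end{equation}
Applying the chain rule backwards in time, we also get
\[
H(\sigma_0,\ldots,\sigma_{n-1})\le H(z_n)+\sum_{k<n}H(\sigma_k\,|\,z_{k+1})+\sum_{k<n}H(z_k\,|\,\sigma_k,z_{k+1}).
\]
Here $H(z_n)\le C\alpha n$ by \eqref{eq:typical}. We estimate the last sum. Given $\sigma_k$ and $z_{k+1}$, there are at most $Ce^{dt_k}$ possibilities for $z_k$. If $t_k\le T$ and both $k$ and $k+1$ are resonant, then
\begin{equation}\label{eq:close}
|\sigma_k^{-1}z_k-B_k^{-1}z_{k+1}|\le\delta(1+e^T),
\end{equation}
and this leaves only one possibility. Let $p_k$ be the probability that $k$ or $k+1$ is not resonant, so that $\sum_{k<n}p_k\le2\delta n$. The indices with $t_k>T$ contribute at most $C\alpha n$ to the sum. Each other index contributes at most $H(p_k,1-p_k)+Cp_k(1+T)$, and by concavity these terms add up to at most $\alpha n$ when $\delta$ is small. Therefore
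\begin{equation}\label{eq:backward}
\sum_{k<n}H(\sigma_k\,|\,z_{k+1})\ge n(\log|\Sigma|-C\alpha).
\end{equation}

By \eqref{eq:typical}, \eqref{eq:forward} and \eqref{eq:backward}, there is $k\le n/2$ such that $t_k\le T$, $p_k\le C\alpha$, and both $H(\sigma_k|z_k)$ and $H(\sigma_k|z_{k+1})$ are at least $\log|\Sigma|-C\alpha$. Let $m$ and $m'$ be the laws of $z_k$ and $z_{k+1}$. By Pinsker's inequality, $\sigma_k$ is nearly uniform, and conditioning on any value $\sigma_k=\sigma$ changes $m$ and $m'$ by at most $C\sqrt\alpha$ in total variation. Under this conditioning, \eqref{eq:close} still holds with probability at least $1-C\alpha$.

Let $\varphi$ be the uniform probability measure on the ball of radius $\sqrt\delta$ about $0$. We conclude that, for all $\sigma\in\Sigma$,
\[
\|\sigma^{-1}(m*\varphi)-(B_k^{-1}m')*\varphi\|\le C\sqrt\alpha+C\sqrt\delta\,(1+e^T)\le C\sqrt\alpha.
\]
The second measure does not depend on $\sigma$. Hence each element of $\Sigma\Sigma^{-1}$ moves $m*\varphi$ by at most $C\sqrt\alpha$. Every $\zeta$ in the support of $m*\varphi$ satisfies $\|\langle\zeta,u_1\rangle\|_\Z\le C\sqrt\delta$ and $|\zeta|\ge e^{\bar tn/4}-C$. This contradicts Theorem~\ref{thm:technical}.
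\end{proof}

\section{Full dimension}\label{sec:dimension}

We prove Proposition~\ref{prp:dimension}. The rotations enter through the following result.

\begin{abcthm}[Varj\'u {\cite[Theorem 6]{Var13}}]\label{thm:varju}
Let $\mu$ be a probability measure on $\SO(d)$, $d\ge3$, such that $\supp\mu\cdot(\supp\mu)^{-1}$ generates a dense subgroup. Then there is $c>0$ such that, for $r\ge2$, we have $\|\pi(\mu)\|\le1-c\log^{-2}r$ for every non-trivial irreducible representation $\pi$ whose highest weight has norm at most $r$.
\end{abcthm}

If we approximate a Lipschitz function $\varphi$ by matrix coefficients of weight at most $r=\exp(cl^{1/3})$, this gives the usual consequence
\begin{equation}\label{eq:mixing}
\Bigl|\E[\varphi(\theta(\kappa_1\cdots\kappa_l))]-\int_{\SO(d)}\varphi\Bigr|\le Ce^{-cl^{1/3}}\|\varphi\|_{\rm Lip}.
\end{equation}

\subsection{Information at small scales}

Write $h(\cdot)$ for differential entropy, so that $I_r(Z)=h(Z+rG)-h(rG)$. We use three standard facts.

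\begin{enumerate}
\item[(a)] If $Y$ and $Z$ are independent, then $I_r(Y+Z)-I_r(Z)=I(Y;Y+Z+rG)$. This quantity is non-increasing in $r$, and it lies between $0$ and $I_r(Y)$.
\item[(b)] For $r<r'$, the difference $I_r(Z)-I_{r'}(Z)$ lies in $[0,d\log(r'/r)]$. It is invariant under isometries and concave in the law of $Z$. In particular, it does not decrease when an independent vector is added to $Z$.
\item[(c)] $I_r(Z)\le\E|Z-z|^2/(2r^2)$ for every $z\in\R^d$.
\end{enumerate}
For the concavity in (b), note that $h(Z+r'G)-h(Z+rG)$ is the mutual information across a channel with Gaussian input and additive noise $Z+rG$, and that mutual information is convex in the channel. By (b) and (c), the function $F$ is non-decreasing and $d$-Lipschitz, and $0\le F(t)\le C+d\max(t,0)$.

\begin{lem}\label{lem:slope}
The limit $\alpha=\lim_{t\to\infty}F(t)/t\le d$ exists, and $F(t+\rho)-F(t)\le\alpha\rho+C$ for all $t\in\R$ and $\rho\ge0$.
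\end{lem}

\begin{proof}
Given $s\ge0$, let $j$ be the first index with $\tau_j\ge s$. Then $X=Y_j+A_j\tilde X$, and the two summands are independent given $\omega$. The vector $\tilde X$ together with the shifted sequence $(\omega_{j+i})_{i\ge1}$ is a copy of $(X,\omega)$ independent of $A_j$. Since $\tau_j-s$ is bounded, (b) yields
\[
F(s+t+\rho)-F(s+t)\ge F(t+\rho)-F(t)-C.
\]
For $t=0$ this says that $F$ is superadditive up to a constant, so the limit exists. Averaging over $s=0,\rho,2\rho,\ldots$ gives the second claim.
\end{proof}

Let $n$ be large. We leave a gap of $l=\lfloor\sqrt n\rfloor$ letters after time $n$, and we put
\[
X'=X-Y_{n+l},\qquad J(r)=I(Y_n;Y_n+X'+rG),\qquad r_*=e^{-\chi n}.
\]

\begin{lem}\label{lem:cost}
We have $\E[J(0+)-J(r_*)]=o(n)$.
\end{lem}

\begin{proof}
By (a), $J(r)\le I_r(X)-I_r(X')$. Hence $\E[J(e^{-t})]\le F(t)-\E[F(t-\tau_{n+l})]$. The left side increases with $t$, and the average of the right side over $t\in[0,T]$ tends to $\alpha\chi(n+l)$ as $T\to\infty$. Thus $\E[J(0+)]\le\alpha\chi(n+l)$.

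On the other hand, (a) gives $J(r_*)\ge I_{r_*}(X)-I_{r_*}(X-Y_n)-I_{r_*}(X')$. The expectation of the right side is
\[
F(\chi n)-\E[F(\chi n-\tau_n)]-\E[F(\chi n-\tau_{n+l})]=\alpha\chi n-o(n).\qedhere
\]
\end{proof}

\subsection{Reading off a small translation}

Suppose from now on that $\alpha<d$. We show that $X'$ is then too sparse to conceal a translation. Put $K=\exp(\log^2n)$. In the next lemma $\omega_1,\ldots,\omega_n$ are fixed, and the expectation is over the remaining $\omega_j$.

\begin{lem}\label{lem:window}
There are $L,c,C>0$ such that the following holds for all large $n$ and all $\ell>0$. Let $Z$ be a random vector independent of $(X',\omega)$, whose support is finite and has diameter at most $K\ell$. Let $\cP$ be a partition of $\R^d$ into cubes of diameter $\ell$, and let $b$ be the probability that $Z$ is within $\ell/K$ of the boundary of its cube $\cP(Z)$. Then
\[
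\E[I(Z;Z+X'+K^{-L}\ell G)]\ge cH(\cP(Z))-C(b+K^{-1})\log K.
\]
\end{lem}

\begin{proof}
Put $\gamma=(d-\alpha)/2$ and $L=\lceil(11d+7)/\gamma\rceil$. Rescale so that $\ell=1$. Then $X'=a\theta\tilde X$, where $\theta=\theta(\kappa_1\cdots\kappa_{n+l})$ and the scalar $a$ takes at most $n^C$ values. The vector $\tilde X$ together with $\tilde\omega=(\omega_j)_{j>n+l}$ is a copy of $(X,\omega)$ independent of $(a,\theta)$.

Let $W=X'+K^{-L}G$, and let $f$ be its density given $\omega$. Let $\bar f$ be the convolution of $f$ with the probability density proportional to $e^{-|x|/K}$, and put
\[
E=\{x:f(x)\ge K^{\gamma L}\bar f(x)\}.
\]

We first show that
\begin{equation}\label{eq:Eprob}
\P(W\in E)\ge\gamma/(2d).
\end{equation}
The function $\log\bar f$ is $1/K$-Lipschitz. For fixed $\omega$, Gibbs' inequality gives
\[
-\E[\log\bar f(W)]\ge-\E[\log\bar f(X'+KG)]-C\ge h(X'+KG)-C.
\]
We subtract $h(W)$, average over $\omega$ and use Lemma~\ref{lem:slope}. The result is
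\[
\E\Bigl[\log\frac{f(W)}{\bar f(W)}\Bigr]\ge2\gamma(L+1)\log K-C.
\]
A Gaussian density of width $K^{-L}$ is everywhere bounded by a constant times its own average over the ball of radius $K^{-L}$ about the point. Hence $f\le CK^{d(L+1)}\bar f$, and \eqref{eq:Eprob} follows.

Next we show that
\begin{equation}\label{eq:affinity}
\E\Bigl[\int_E\sqrt{f(x)f(x+y)}\,dx\Bigr]\le K^{-2}\qquad\text{if }K^{-1}\le|y|\le K.
\end{equation}
Fix $\tilde\omega$. Then $f=f_a\circ\theta^{-1}$ and $E=\theta E_a$, where $f_a$ and $E_a$ depend only on $a$. Let $\sigma$ be the law of $-\theta^{-1}y$. The conditional expectation of the integral is at most $\sum_a\langle1_{E_a}\sqrt{f_a},\sigma*\sqrt{f_a}\rangle$, so it suffices to bound each term by $CK^{-3}$.

Let $\varphi$ be the uniform density on the ball of radius $K^{-10}$. The density $\sigma*\varphi$ is at most $CK^{10d}$, and it vanishes outside the ball of radius $2K$. So on $E_a$ we have
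\[
\sigma*\varphi*\sqrt{f_a}\le(\sigma*\varphi*f_a)^{1/2}\le(CK^{11d}\bar f_a)^{1/2}\le CK^{-3}\sqrt{f_a}.
\]
It remains to estimate $\|(\sigma-\sigma*\varphi)*\sqrt{f_a}\|_2$, which we do by Plancherel's formula. For $|\xi|\le K^5$ we have $|1-\wh\varphi(\xi)|\le CK^{-5}$. For $K^5\le|\xi|\le K^{L+4}$, we combine \eqref{eq:mixing} with the decay of the Fourier transform of the sphere and get
\[
|\wh\sigma(\xi)|\le C(|\xi||y|)^{-1}+CK^{L+5}e^{-cn^{1/6}}\le CK^{-4}.
\]
Finally, $\|\nabla\sqrt{f_a}\|_2\le CK^L$ by convexity of the Fisher information, so the frequencies $|\xi|>K^{L+4}$ contribute at most $CK^{-4}$. This proves \eqref{eq:affinity}.

Now write $O=Z+W$ and $I=I(Z;O)$. Let $\tilde f$ be the density of $O$ given $\omega$, and let $\psi(x)=x-1-\log x\ge0$. The ratio $\tilde f(O)/f(W)$ has mean $1$, so $\E I=\E[\psi(\tilde f(O)/f(W))]$. Hence
\begin{equation}\label{eq:peak}
\P\bigl(f(W)>K\tilde f(O)\bigr)\le2\,\E I/\log K.
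\end{equation}
Let $Z'$ be a conditionally independent copy of $Z$ given $O$ and $\omega$. Then \eqref{eq:peak} also holds with $W'=O-Z'$ in place of $W$. If $p$ denotes the law of $Z$, the density of $(Z,Z',W)$ at $(z,z',x)$ is
\[
p(z)p(z')\frac{f(x)f(x+z-z')}{\tilde f(x+z)}.
\]
Outside the two events in \eqref{eq:peak}, this is at most $Kp(z)p(z')\sqrt{f(x)f(x+z-z')}$. If $\cP(Z')\ne\cP(Z)$, then either $|Z-Z'|\ge1/K$, or $Z$ is within $1/K$ of the boundary of its cube. So \eqref{eq:affinity} gives
\begin{equation}\label{eq:confusion}
\P\bigl(W\in E,\ \cP(Z')\ne\cP(Z)\bigr)\le b+K^{-1}+4\,\E I/\log K.
\end{equation}

Let $q_0$ be the prior probability of the cube $\cP(Z)$, and let $q_1$ be the probability of this cube given $O$ and $\omega$. As above,
\[
\E I\ge\E[I(\cP(Z);O)]=\E[\psi(q_0/q_1)].
\]
Put $V=\min(\log q_0^{-1},(d+2)\log K)\,1_{q_0\le1/2}$. If $q_1\ge3/4$, then $\psi(q_0/q_1)\ge cV$. Since $V$ is a function of $Z$, it is independent of the event $W\in E$. Therefore
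\[
\E I\ge c\,\E[V]\,\P(W\in E)-C\log K\cdot\P(W\in E,\ q_1<3/4).
\]
The last probability is at most four times the left side of \eqref{eq:confusion}. We use \eqref{eq:Eprob} and move the multiple of $\E I$ to the left, which gives
\[
\E I\ge c\,\E[V]-C(b+K^{-1})\log K.
\]

It remains to note that $H(\cP(Z))\le3\E[V]+C/K$. Indeed, the support of $Z$ meets at most $CK^d$ cubes, so those of probability less than $K^{-d-2}$ contribute at most $C/K$ to the entropy. A cube of probability $q_0>1/2$ contributes at most $1-q_0\le\E[V]/\log2$. The other cubes contribute at most $\E[V]$.
\end{proof}

\subsection{Proof of Proposition~\ref{prp:dimension}}

We continue to assume that $\alpha<d$. Fix $\omega_1,\ldots,\omega_n$, and consider the non-zero distances between points in the support of $Y_n$. Put $\ell_0=r_*/K$. Given $\ell_{k-1}$, define $\ell_k$ so that $K\ell_k$ is the largest of these distances not exceeding $\ell_{k-1}$. The sequence ends at the first index $k_0$ for which no such distance is at most $\ell_{k_0}$.

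We claim that $k_0\le Cn^2$. There are differences of support points of lengths $K\ell_1,\ldots,K\ell_{k_0}$. These lengths decrease by a factor at least $K$ at each step, so the $2^{k_0}$ subset sums of the differences are distinct. But each difference is a combination, with coefficients $0,\pm1$, of the at most $Cn$ vectors $A_{j-1}v(\kappa)$ with $j\le n$ and $\kappa\in\supp\eta$. Thus $2^{k_0}\le(2k_0+1)^{Cn}$, which proves the claim.

Let $\cP_k$ be a partition into cubes of diameter $\ell_k$. By averaging over its translates, we can arrange that $Y_n$ is within $\ell_k/K$ of the boundary of its cube with probability at most $C/K$. The partition $\cP_{k_0}$ separates the support of $Y_n$, and $Y_n$ is bounded. Hence
\begin{equation}\label{eq:chain}
H(Y_n)\le d\chi n+C\log K+\sum_{k=1}^{k_0}H\bigl(\cP_k(Y_n)\,|\,\cP_{k-1}(Y_n)\bigr).
\end{equation}

Let $Z$ have the law of $Y_n$ conditioned on a cube of $\cP_{k-1}$. Its support has diameter at most $K\ell_k$. By (a) and the concavity in (b), the difference $J(K^{-L}\ell_k)-J(K^2\ell_k)$ is at least the average, over these cubes, of
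\[
I(Z;Z+X'+K^{-L}\ell_kG)-I(Z;Z+X'+K^2\ell_kG).
\]
The second term is at most $K^{-2}$ by (a) and (c). Lemma~\ref{lem:window} now gives
\[
\E[J(K^{-L}\ell_k)-J(K^2\ell_k)]\ge cH\bigl(\cP_k(Y_n)\,|\,\cP_{k-1}(Y_n)\bigr)-CK^{-1}\log K.
\]
The intervals $[K^{-L}\ell_k,K^2\ell_k]$ with $k\ge1$ lie in $(0,r_*]$, and no point belongs to more than $L+3$ of them. We sum over $k$, average over $\omega_1,\ldots,\omega_n$, and use \eqref{eq:chain} and \eqref{eq:excess}. We obtain
\[
(L+3)\,\E[J(0+)-J(r_*)]\ge c(c_2n-C\log K)-Cn^2K^{-1}\log K.
\]
For large $n$ this contradicts Lemma~\ref{lem:cost}. Hence $\alpha=d$. \qed

\section{Absolute continuity}\label{sec:ac}

We assume the hypotheses of Theorem~\ref{thm:ac}, and we arrange \eqref{eq:excess} as in Section~\ref{sec:notation}. We first pass from entropy to $L^p$ norms with $p$ near $1$, as Shmerkin and Solomyak do in \cite{SS16}. Let $B(0,R_0)$ be a ball that is mapped into itself by every map in $\supp\eta$. Let $g_{n,\omega}$ be the density, given $\omega$, of $Y_n+A_nU$, where $U$ is an independent uniform point of this ball.

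\begin{lem}\label{lem:Lp}
For every $\e>0$ there are $p\in(1,2)$ and $n_0\ge1$ such that
\[
\E\bigl[\|g_{n,\omega}\|_p^p\bigr]\le Ce^{\e(p-1)n}
\]
for all multiples $n$ of $n_0$.
\end{lem}

\begin{proof}
Let $\mu_n$ be the law of $Y_n$ given $\omega$. Put $r_n=\|A_n\|$ and
\[
\Theta_n=r_n^{-d}\mu_n(B(Y_n,2R_0r_n)).
\]
For fixed $\omega$, the mean of $-\log\mu_n(B(Y_n,2R_0r_n))$ is at least the entropy of $Y_n$ with respect to a grid of side $r_n$, minus a constant. Hence it is at least $I_{r_n}(Y_n)-C$. By (a)--(c) of Section~\ref{sec:dimension},
\[
I_{r_n}(Y_n)\ge I_{r_n}(X)-C\ge I_{e^{-\chi n}}(X)-d|\tau_n-\chi n|-C.
\]
Proposition~\ref{prp:dimension} now gives $\E[\log\Theta_n]\le o(n)$. Choose $n_0$ with $\E[\log\Theta_{n_0}]<\e n_0$. As $\Theta_{n_0}$ takes finitely many values, we have $\E[\Theta_{n_0}^{p-1}]\le e^{\e(p-1)n_0}$ for $p$ close to $1$.

Let $g$ be any density supported in $B(0,R_0)$, and let $g'$ be its image under $A_{n_0}$. By H\"older's inequality,
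\[
(\mu_{n_0}*g')(x)^p\le\int\mu_{n_0}(B(y,2R_0r_{n_0}))^{p-1}g'(x-y)^p\,d\mu_{n_0}(y).
\]
Integrating in $x$ gives $\|\mu_{n_0}*g'\|_p^p\le\E[\Theta_{n_0}^{p-1}\,|\,\omega]\,\|g\|_p^p$. We apply this to successive blocks of length $n_0$, which are independent, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ac}]
For dyadic $\rho\ge2$, let $\psi_\rho$ be the usual Littlewood--Paley kernel, whose Fourier transform is supported in $\rho/2\le|\xi|\le2\rho$. Consider the operator
\[
(g_\omega)_\omega\mapsto\psi_\rho*\E[\beta_\omega*g_\omega],
\]
from $L^p$ functions of $(\omega,x)$ to $L^p(\R^d)$. Its norm is at most $C$ for $p=1$. For $p=2$ its norm is at most $C\rho^{-c_1/2}$, by Plancherel's formula, the Cauchy--Schwarz inequality in $\omega$, and Proposition~\ref{prp:decay}. By the Riesz--Thorin theorem, its norm is at most $C\rho^{-c_1(1-1/p)}$ for $1<p<2$.

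Let $\bar\lambda<1$ be the largest contraction ratio, and put $C_1=(d+2)/\log\bar\lambda^{-1}$. Apply Lemma~\ref{lem:Lp} with $\e=c_1/(2C_1)$. Let $n$ be the least multiple of $n_0$ exceeding $C_1\log\rho$, and put $\nu_n=\E[\beta_\omega*g_{n,\omega}]$. Then
\[
\|\psi_\rho*\nu_n\|_p\le C\rho^{-c_1(1-1/p)/2}.
\]
By \eqref{eq:split}, the measures $\nu$ and $\nu_n$ can be coupled at distance at most $C\bar\lambda^n$. Hence
\[
\|\psi_\rho*(\nu-\nu_n)\|_p\le C\bar\lambda^n\|\nabla\psi_\rho\|_p\le C\rho^{-1}.
\]
So $\|\psi_\rho*\nu\|_p\le C\rho^{-s_0}$ for some $s_0>0$. Summing over dyadic $\rho$, we find that $\nu$ has a density in $W^{s,p}(\R^d)$ for every $0<s<s_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bernoulli}]
The law in question is the self-similar measure of the random map $x\mapsto\lambda U_1x\pm v$. By the assumption on $\lambda$, the $2^n$ sums $\sum_{j<n}\pm\lambda^jU_1\cdots U_jv$ are distinct for every choice of the rotations. Hence $\htr\ge\log2>d\log\lambda^{-1}=d\chi$, and Theorem~\ref{thm:ac} applies.
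\end{proof}

\begin{thebibliography}{GSSY16}

\bibitem[BdS16]{BdS16} Y. Benoist and N. de Saxc\'e, \emph{A spectral gap theorem in simple Lie groups}, Invent. Math. \textbf{205} (2016).

\bibitem[Ber90]{Ber90} V. G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, American Mathematical Society, 1990.

\bibitem[BG08]{BG08} J. Bourgain and A. Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $\mathrm{SU}(2)$}, Invent. Math. \textbf{171} (2008).

\bibitem[Bur91]{Bur91} M. Burger, \emph{Kazhdan constants for $\mathrm{SL}(3,\Z)$}, J. Reine Angew. Math. \textbf{413} (1991).

\bibitem[CHL21]{CHL21} L. Chen, S. Hurtado and H. Lee, \emph{A height gap in $GL_d(\overline{\mathbb Q})$ and almost laws}, arXiv:2110.15404.

\bibitem[CT11]{CT11} Y. Cornulier and R. Tessera, \emph{A characterization of relative Kazhdan property T for semidirect products with abelian groups}, Ergodic Theory Dynam. Systems \textbf{31} (2011).

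\bibitem[Erd40]{Erd40} P. Erd\H os, \emph{On the smoothness properties of a family of Bernoulli convolutions}, Amer. J. Math. \textbf{62} (1940).

\bibitem[Fur76]{Fur76} H. Furstenberg, \emph{A note on Borel's density theorem}, Proc. Amer. Math. Soc. \textbf{55} (1976).

\bibitem[GSSY16]{GSSY16} D. Galicer, S. Saglietti, P. Shmerkin and A. Yavicoli, \emph{$L^q$ dimensions and projections of random measures}, Nonlinearity \textbf{29} (2016).

\bibitem[Hoc14]{Hoc14} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. \textbf{180} (2014).

\bibitem[JS26]{JS26} X. Jin and T. Sahlsten, \emph{Absolute continuity of projections and dimension conservation for self-similar sets and measures}, arXiv:2609.29301.

\bibitem[Kah71]{Kah71} J.-P. Kahane, \emph{Sur la distribution de certaines s\'eries al\'eatoires}, M\'em. Soc. Math. France \textbf{25} (1971).

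\bibitem[KK24]{KK24} S. Kittle and C. Kogler, \emph{On absolute continuity of inhomogeneous and contracting on average self-similar measures}, arXiv:2409.18936.

\bibitem[KK26]{KK26} S. Kittle and C. Kogler, \emph{The exact overlaps conjecture for self-similar measures on the real line}, arXiv:2610.10511.

\bibitem[LV16]{LV16} E. Lindenstrauss and P. P. Varj\'u, \emph{Random walks in the group of Euclidean isometries and self-similar measures}, Duke Math. J. \textbf{165} (2016).

\bibitem[OAI26]{OAI26} OpenAI, \emph{The entropy-rate dimension formula for self-similar measures on the line}, preprint, github.com/openai/math, 2026.

\bibitem[Row80]{Row80} L. H. Rowen, \emph{Polynomial identities in ring theory}, Academic Press, 1980.

\bibitem[SSS18]{SSS18} S. Saglietti, P. Shmerkin and B. Solomyak, \emph{Absolute continuity of non-homogeneous self-similar measures}, Adv. Math. \textbf{335} (2018).

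\bibitem[Sah23]{Sah23} T. Sahlsten, \emph{Fourier transforms and iterated function systems}, arXiv:2311.00585.

\bibitem[Sha99]{Sha99} Y. Shalom, \emph{Bounded generation and Kazhdan's property (T)}, Publ. Math. IH\'ES \textbf{90} (1999).

\bibitem[Shm14]{Shm14} P. Shmerkin, \emph{On the exceptional set for absolute continuity of Bernoulli convolutions}, Geom. Funct. Anal. \textbf{24} (2014).

\bibitem[SS16]{SS16} P. Shmerkin and B. Solomyak, \emph{Absolute continuity of self-similar measures, their projections and convolutions}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem[SV19]{SV19} K. Simon and L. V\'ag\'o, \emph{Singularity versus exact overlaps for self-similar measures}, Proc. Amer. Math. Soc. \textbf{147} (2019).

\bibitem[Sol95]{Sol95} B. Solomyak, \emph{On the random series $\sum\pm\lambda^n$ (an Erd\H os problem)}, Ann. of Math. \textbf{142} (1995).

\bibitem[Tho13]{Tho13} A. Thom, \emph{Convergent sequences in discrete groups}, Canad. Math. Bull. \textbf{56} (2013).

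\bibitem[Var13]{Var13} P. P. Varj\'u, \emph{Random walks in compact groups}, Doc. Math. \textbf{18} (2013), arXiv:1209.1745.

\end{thebibliography}

\end{document}
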